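\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dar}{\delta_{\mathrm{ar}}}

\title{Arithmeticity and Temperedness of Discrete Subgroups\\ in Products of Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a discrete subgroup of $\PSL_2(\R)\times H$, with $H$ semisimple, which projects densely to both factors is either a lattice or tempered. In particular, if it is coamenable then it is a lattice. This was known for almost every stabilizer of an irreducible probability-preserving action of a real Lie group of this form; here no invariant measure is assumed.

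We also prove an arithmeticity theorem in which $H$ is an arbitrary locally compact second countable group and finite covolume is replaced by the condition that a critical exponent exceed $\frac12$.

The method is a counting argument, based on the dimension of Furstenberg measures, which forces a critical exponent to jump from $\frac12$ to $1$, followed by a concentration argument based on local spectral gap.
\end{abstract}

\section{Introduction}

Stuck and Zimmer \cite{SZ} showed that a faithful irreducible probability-preserving action of a higher-rank semisimple Lie group with property $(T)$ is essentially free or essentially transitive. For products of groups, their theorem was extended by Bader and Shalom \cite{BS}, and then by Creutz \cite{Cr} and by Hartman and Tamuz \cite{HT}, who need property $(T)$ for only one factor. The argument in \cite{Cr} has two steps. If the stabilizers project densely to both factors then the action is weakly amenable (\cite[Theorem 7.3]{Cr}), so the stabilizers are coamenable. Property $(T)$ then turns coamenability into finite covolume. Machado and Yifrach \cite{MY} recently carried out the second step with local spectral gap in place of property $(T)$. This settles the Stuck--Zimmer conjecture for irreducible lattices in semisimple real Lie groups, and for the ambient groups when they have an $\SL_2(\R)$ factor.

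These theorems concern almost every stabilizer, and their proofs depend on the invariant measure. They leave open whether density of the projections is by itself the source of the rigidity. Is every discrete subgroup of a product of semisimple groups with dense projections a lattice? Brody, Fisher, Mj and van Limbeek \cite[Section 3]{BFMV} pose this problem and relate it to the question of Greenberg \cite{Gr} and Shalom on groups with dense commensurator. It is open for $\PSL_2(\R)\times\PSL_2(\R)$. Gelander \cite[Conjecture 5.6]{Ge} has proposed deducing the Stuck--Zimmer conjecture from a statement about individual coamenable subgroups. The known criteria for an individual subgroup assume additional structure, such as being confined in a strong sense (Bader, Gelander and Levit \cite{BGL}, following Fr\k{a}czyk and Gelander \cite{FG}) or, for the commensurator question, being normal in a lattice \cite{FMV}.

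We answer the question, when one factor is $\PSL_2(\R)$, for every subgroup whose quasi-regular representation is not weakly contained in the regular representation:

\begin{theorem*}[Theorem \ref{T:main}]
Let $G=\PSL_2(\R)\times H$ where $H$ is a semisimple group (real, $p$-adic or mixed) with trivial center and no compact factors. Let $\Gamma<G$ be a discrete subgroup which projects densely to $\PSL_2(\R)$ and to $H$. Then either $\Gamma$ is a lattice or $L^2(\Gamma\backslash G)$ is tempered.
\end{theorem*}

The group $\Gamma$ is not assumed to be finitely generated, to have algebraic entries or to lie in a lattice. The corresponding statement for Zariski dense subgroups of higher-rank simple groups is false \cite{FO}. In particular, the second step above needs neither property $(T)$ nor a measure:

\begin{corollary*}[Corollary \ref{C:coamenable}]
Let $G$ and $\Gamma$ be as above. If $\Gamma$ is coamenable in $G$ then $\Gamma$ is a lattice.
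\end{corollary*}

Geometrically, the theorem determines the bottom of the spectrum of the Laplacian:

\begin{corollary*}[Corollary \ref{C:laplace}]
Let $\Gamma<\PSL_2(\R)\times\PSL_2(\R)$ be discrete with dense projections. Then $\Gamma\backslash(\HH^2\times\HH^2)$ either has finite volume or has $\lambda_0=\frac12$, the value for $\HH^2\times\HH^2$ itself.
\end{corollary*}

Behind these results is an arithmeticity theorem which makes no algebraic assumption on the second factor. Fix $o\in\HH^2$.

\begin{theorem*}[Theorem \ref{T:arith}]
Let $H$ be a locally compact second countable group, $\Gamma<\SL_2(\R)$ a finitely generated dense subgroup and $\rho:\Gamma\to H$ a homomorphism with discrete graph. Suppose that for some compact $V\subseteq H$,
\[
\limsup_{R\to\infty}\frac1R\log\#\{\gamma\in\Gamma:\rho(\gamma)\in V,\ d(o,\gamma o)\le R\}>\frac12 .
\]
Then $\Gamma$ is $S$-arithmetic.
\end{theorem*}

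This applies to commensurators of Fuchsian groups of critical exponent greater than $\frac12$ (Corollary \ref{C:comm}). We do not decide whether the tempered alternative in the main theorem ever occurs: our counting argument gains nothing when the exponent is at most $\frac12$.

\subsection{The Jump of the Critical Exponent}

Call an element of $\Gamma$ \emph{horizontal} when it is bounded in $H$ and \emph{vertical} when it is bounded in $\SL_2(\R)$, and let $\delta$ be the growth exponent of the horizontal elements. Given a vertical element $b$, there are $e^{2\delta R}$ products $zbz'$ with $z,z'$ horizontal of size $R$. One expects a proportion $e^{-R}$ of them to be vertical again. If $\delta>\frac12$, this produces more vertical elements than there are, unless many of the products coincide. Coincidences can only come from elements which are bounded at every other place of the trace field, and counting them yields
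\[
2\delta-1\le(2\dar-1)^2 ,
\]
where $\dar>\frac12$ is the exponent of those elements. Applied with $\delta=\dar$, this forces $\dar=1$.

The idea of going out and coming back, and the threshold $\frac12$, are modeled on the work of Lalley and Sellke \cite{LS} on branching Brownian motion. The equidistribution we need comes from the dimension formula of Hochman and Solomyak \cite{HS}. The square on the right-hand side is a large deviation form of Ledrappier's inequality $4\lambda_0\le h$ between the bottom of the spectrum and entropy \cite{Le}.

\subsection{Generic Products}

To count coincidences we must recover the factors of a product from the product. We do so by ping-pong at all places at once, in the manner of Abels, Margulis and Soifer \cite{AMS} and of Quint \cite{Qu}. If some trace is transcendental, the product formula for a function field shows that there are no coincidences at all. This is how algebraicity is obtained.

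\subsection{From Exponent One to Finite Covolume}

Once the entries are algebraic, the spectral gap theorems of Boutonnet, Ioana and Salehi Golsefidy \cite{BISG} and of Salehi Golsefidy \cite{SG} apply. Using local spectral gap as a substitute for property $(T)$ is the idea of \cite{MY}, where the ergodic theorem is used to return to a region in which the gap is uniform. We have no ergodic theorem. Instead we show that the distance to the orbit of $\Gamma$ is concentrated on each large sphere, and that its typical value can be halved by changing the radius slightly.

\section{Preliminaries}

The letters $c,C$ denote positive constants which may change from line to line. We write $\pi$ for the quasi-regular representation under discussion and $\lambda_H$ for the regular representation of $H$.

\subsection{Semisimple Groups and Tempered Representations}

\begin{definition}
A \textbf{semisimple group} is a finite nonempty product of groups $\mathbf H(K)/Z(\mathbf H(K))$, where $K$ is a local field of characteristic zero and $\mathbf H$ is simply connected, absolutely almost simple and $K$-isotropic. A unitary representation is \textbf{tempered} when it is weakly contained in the regular representation.
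\end{definition}

Let $H$ be semisimple, $K_H$ a good maximal compact subgroup and $\Xi$ the Harish-Chandra function. Let $\ell_H(h)$ be the sum of the positive roots, with multiplicities, evaluated at the Cartan projection of $h$. The function $\ell_H$ is symmetric, subadditive and coarsely equivalent to word length. If $U$ is a compact bi-$K_H$-invariant identity neighborhood then $\vol(UhU)\asymp e^{\ell_H(h)}$, and $\{\ell_H\le n\}$ is covered by $e^{n+o(n)}$ translates of $U$. For a bi-$K_H$-invariant probability measure $\mu$ one has $\|\lambda_H(\mu)\|=\int\Xi\,d\mu$.

\begin{lemma}\label{L:CHH}
Let $H$ and $H'$ be semisimple and $\Gamma<H'\times H$ discrete. If $L^2(\Gamma\backslash(H'\times H))$ is not tempered as a representation of $H$ then $\|\pi(\mu)\|>\|\lambda_H(\mu)\|$ for some compactly supported symmetric bi-$K_H$-invariant probability measure $\mu$ on $H$.
\end{lemma}
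\begin{proof}
Otherwise, averaging over $K_Hh^{\pm1}K_H$ gives $\langle\pi(h)f,f\rangle\le\Xi(h)\|f\|^2$ for all $K_H$-invariant $f\ge0$. Every bounded compactly supported function is dominated by such an $f$, so a dense set of vectors has matrix coefficients in $L^{2+\epsilon}(H)$ for all $\epsilon>0$. This implies temperedness \cite[Theorem 1]{CHH}.
\end{proof}

\subsection{Discrete Pairs}

Let $\HH^2$ have curvature $-1$, let $B_R$ be the ball of radius $R$ about $o$, and write $|g|=d(o,go)=2\log\|g\|$ for $g\in\SL_2(\R)$.

\begin{definition}
A \textbf{discrete pair} $(\Gamma,\rho)$ consists of a finitely generated dense subgroup $\Gamma<\SL_2(\R)$ and a homomorphism $\rho:\Gamma\to H$, with dense image and discrete graph, to a locally compact second countable group. Its \textbf{exponent} is
\[
\delta=\limsup_{R\to\infty}\frac1R\log\#\{\gamma\in\rho^{-1}(V):|\gamma|\le R\},
\]
where $V$ is a compact identity neighborhood in $H$.
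\end{definition}

Any compact set is covered by finitely many sets $\rho(\gamma)V$, so $\delta$ does not depend on $V$. It is also unchanged on passing to a finite index subgroup and the closure of its image. By discreteness, a unit ball contains $\gamma o$ for boundedly many $\gamma\in\rho^{-1}(V)$, so $\delta\le1$. We take $V$ symmetric and generating $H$.

\begin{definition}
A \textbf{length} on $H$ is a symmetric subadditive function $\ell\ge0$, bounded on compact sets, such that $\{\ell\le n\}\subseteq V^{C(n+1)}$ for all $n$.
\end{definition}

Word length with respect to $V$ is a length, and so is $\ell_H$. Fix a length $\ell$ and write $\ell(\gamma)$ for $\ell(\rho(\gamma))$. Write $|\gamma|_\Gamma$ for word length in $\Gamma$. By density, $V^2\subseteq\rho(E)V$ for a finite $E\subseteq\Gamma$, so $V^{n+1}\subseteq\rho(E^n)V$. Hence there is $C_0$ such that $\{\ell\le n\}$ is covered by $Ce^{C_0n}$ translates of $V$ and, for $0<\epsilon<1$,
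\begin{equation}\label{E:count}
\#\{\gamma:|\gamma|\le R,\ \ell(\gamma)\le n\}\le C_\epsilon e^{(\delta+\epsilon)R+C_0n}.
\end{equation}
The same reasoning in $\SL_2(\R)$ gives:
\begin{equation}\label{E:correct}
\text{for all $g\in\SL_2(\R)$ there is $\gamma\in\Gamma$ with $|\gamma g|\le1$ and $|\gamma|_\Gamma\le C(|g|+1)$.}
\end{equation}

A suitable finite index subgroup of $\Gamma$ is torsion-free and has the property that its trace field $k\subseteq\R$ is generated by the squares of its traces (Selberg's lemma and \cite[Section 3.3]{MR}). \emph{Until Section \ref{S:final}, $(\Gamma,\rho)$ is a discrete pair and $\Gamma$ has these two properties.}

\subsection{Places}\label{S:places}

We speak of the \textbf{algebraic case} when $k$ is a number field and of the \textbf{transcendental case} otherwise.

In the algebraic case, conjugate $\Gamma$ so that its entries lie in a number field $F$. Let $v_1$ be the place of $k$ given by $k\subseteq\R$, and call the places of $F$ above $v_1$ \textbf{distinguished}.

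In the transcendental case, let $F\subseteq\mathbb C$ be a finitely generated field containing the entries. Regard $F$ as a function field in one variable over a subfield over which some trace is transcendental. To the places of this function field we add one distinguished place, the absolute value of $\mathbb C$, which takes no part in the product formula.

In both cases we replace $F$ by finite extensions when convenient. Let $P$ be the finite set of places at which $\Gamma$ is unbounded and $P'\subseteq P$ the set of those which are not distinguished. The set $P'$ is nonempty, because $\Gamma$ is not discrete in the first case and because some trace has a pole in the second. Outside $P$ the group $\Gamma$ is bounded, and at almost all places it is integral.

In the algebraic case, the $k$-span of $\Gamma$ is a quaternion algebra \cite[Section 3.2]{MR}. Let $\mathbf G$ be its group of elements of norm one and $S$ the set of places of $k$ at which $\Gamma$ is unbounded. For $v\in S$ we have $G_v=\mathbf G(k_v)\cong\SL_2(k_v)$. At an archimedean $v\notin S$, the group $\Gamma$ lies in a conjugate of $\mathrm{SU}(2)$ and its traces generate $k$, so $\mathbf G(k_v)$ is compact. Therefore $\Gamma$ is contained in a congruence $S$-arithmetic lattice
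\[
\Delta<G_S=G_1\times H_S,\qquad G_1=G_{v_1}=\SL_2(\R),\qquad H_S=\prod_{v\in S\setminus\{v_1\}}G_v .
\]

\begin{definition}
The \textbf{arithmetic exponent} $\dar$ is the exponent of the discrete pair given by the map from $\Gamma$ to its closure in $H_S$. We say that $\Gamma$, or a group containing it with finite index, is \textbf{$S$-arithmetic} when $k$ is a number field and $[\Delta:\Gamma]<\infty$.
\end{definition}

\subsection{Exponents and Spectra}

Let $G_v$ be $\SL_2$ over a local field, $K_v$ its standard maximal compact subgroup and $X_v=G_v/K_v$, with base point $o$. Thus $X_v$ is $\HH^2$, $\HH^3$ or the set of even vertices of a tree. Scale the metric so that the ball of radius $R\ge1$ has volume $\asymp e^R$, and put $|g|_v=d(o,go)$. In a tree we only consider radii which occur.

Let $\sigma_R=\sigma^v_R$ be the uniform probability measure on the sphere of radius $R$, viewed also as a bi-$K_v$-invariant measure on $G_v$. The nontempered positive definite spherical functions are the $\varphi_s$ with $\frac12<s\le1$. They increase with $s$ and satisfy $\varphi_s(R)\asymp_se^{(s-1)R}$. The tempered ones are bounded in absolute value by $\Xi=\varphi_{1/2}$, and $\varphi_{1/2}(R)\le C(1+R)e^{-R/2}$. The following is a form of the Elstrodt--Patterson--Sullivan theorem.

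\begin{lemma}\label{L:spectrum}
Let $\Lambda<G_v\times H$ be discrete with $H$ unimodular. Let $\delta_v$ be the supremum, over compact $V\subseteq H$, of the exponential growth rate of $\Lambda\cap(G_v\times V)$ with respect to $|\cdot|_v$, and let $\theta=\max(\delta_v,\frac12)$.
\begin{enumerate}
\item[(i)] No $\varphi_s$ with $s>\theta$ occurs in the $G_v$-spectrum of $L^2(\Lambda\backslash(G_v\times H))$. In particular, $\|\pi(\sigma_R)\|\le\varphi_\theta(R)$.
\item[(ii)] If $\delta_v=1$ and $\epsilon>0$ then there are $C$ and a compact $V$ such that, for all large $R$, at least $e^{(1-\epsilon)R}$ elements $\gamma\in\Lambda\cap(G_v\times V)$ satisfy $\big||\gamma|_v-R\big|\le C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f\ge0$ be bounded, compactly supported and $K_v$-invariant. Such functions span a dense subspace of the $K_v$-invariant vectors. By unfolding, $e^R\langle\pi(\sigma_R)f,f\rangle$ is at most a constant times the count in (ii), with $C$ and $V$ depending on $f$. If the spectral measure of $f$ charges $[s,1]$, where $s>\frac12$, then for all large $R$,
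\[
e^R\langle\pi(\sigma_R)f,f\rangle\ge e^R\big(c\varphi_s(R)-C\varphi_{1/2}(R)\big)\ge c'e^{sR}.
\]
This proves (i). Conversely, the number of $\gamma\in\Lambda\cap(G_v\times V)$ with $|\gamma|_v\le R$ is at most $C\int_{|g|_v\le R+2}\langle\pi(g)f,f\rangle\,dg$ for a suitable $f$. So $\delta_v=1$ forces the spectrum to meet $[s,1]$ for every $s<1$, and (ii) follows.
\end{proof}

\subsection{Furstenberg Measures}

Let $\mathcal A\subseteq\SL_2(\R)$ be finite and generate an unbounded strongly irreducible group. Let $w_j$ be the product of $j$ independent uniform elements of $\mathcal A$. Almost surely $|w_j|/j$ tends to a constant $\chi>0$ and $w_jo$ converges to a point of the circle $\partial\HH^2$, whose law is denoted $\nu$. Let $h$ be the limit of $\frac1j$ times the Shannon entropy of $w_j$.

\begin{theorem}[Hochman--Solomyak \cite{HS}]\label{T:HS}
Suppose there is $c>0$ such that any two distinct matrices which are products of $j$ elements of $\mathcal A$ are at distance at least $c^j$. Then $\nu$ is exact dimensional, of dimension $\min(1,h/\chi)$.
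\end{theorem}

\subsection{Expansion on the Boundary}

Let $m_v$ be the $K_v$-invariant probability measure on $\partial X_v$.

\begin{theorem}[Boutonnet--Ioana--Salehi Golsefidy \cite{BISG}, Salehi Golsefidy \cite{SG}]\label{T:expansion}
In the algebraic case, suppose $\Gamma$ is dense in $G_v$. Then there are $c>0$ and a finite symmetric set $T\subseteq\Gamma$ containing $1$ such that, for all measurable $E\subseteq\partial X_v$,
\[
m_v(TE)\ge m_v(E)+c\,m_v(E)(1-m_v(E)).
\]
\end{theorem}

For archimedean $v$, \cite[Theorem A]{BISG} states that a dense subgroup of a connected simple Lie group, with algebraic entries in the adjoint representation, has local spectral gap. That is, for a compact identity neighborhood $B$ there are $C$ and a finite $T$ with $\|f\|_{L^2(B)}\le C\sum_{t\in T}\|tf-f\|_{L^2(B)}$ whenever $\int_Bf=0$. Take $B$ left $K_v$-invariant and let $f$ be the lift of $1_E-m_v(E)$.

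For nonarchimedean $v$, some finite subset of $\Gamma\cap K_v$ generates a dense subgroup of $K_v$. By \cite[Theorem 1]{SG}, a finitely generated matrix group over a number field, with semisimple Zariski closure and bounded at $v$, acts with spectral gap on its $v$-adic closure. So there is a spectral gap on $L^2(K_v)$, hence on $L^2(\partial X_v)$.

\section{Separation in Discrete Pairs}

We first construct large sets of nearly horizontal elements with controlled word length. We then use them to verify the hypothesis of Theorem \ref{T:HS}.

\subsection{Ping-Pong on the Circle}

Let $g^\pm\in\partial\HH^2$ be the direction of $g^{\pm1}o$ seen from $o$. For $r>0$, the element $g$ maps the complement of the $r$-neighborhood of $g^-$ into the $C_re^{-|g|}$-neighborhood of $g^+$.

\begin{lemma}\label{L:pingpong}
There are $C$ and a finite $E\subseteq\Gamma$ with the following property. Let $R\ge C$ and let $Z\subseteq\Gamma$ be finite with $R\le|z|\le R+1$ on $Z$. Suppose each unit ball contains $zo$ for at most $m$ elements $z\in Z$. Then there are $f\in E$, a set $Z'\subseteq Zf$ with $\#Z'\ge\#Z/Cm$, and an arc $I$ of length between $1$ and $3$ such that the arcs $zI$, $z\in Z'$, are disjoint subsets of $I$.

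If the points $z^{-1}o$ satisfy the same hypothesis, then one can also arrange that the arcs $z^{-1}J$, $z\in Z'$, are disjoint subsets of $J=\partial\HH^2\setminus I$.
\end{lemma}
\begin{proof}
Keep a fixed proportion of $Z$ for which all the $z^+$ lie in one short arc and all the $z^-$ lie in one short arc. Multiply on the right by one of finitely many elements of $\Gamma$ close to rotations. We may then assume that the $z^+$ lie in an arc $I_0$ of length $\frac1{10}$ and the $z^-$ are at distance at least $2$ from $I_0$. Let $I$ be the $1$-neighborhood of $I_0$. Then $zI$ and $z^{-1}J$ lie within $Ce^{-R}$ of $z^+$ and $z^-$ respectively. Under the respective hypotheses, each of these arcs meets at most $Cm$ others, and we choose $Z'$ greedily.
\end{proof}

\begin{lemma}\label{L:horizontal}
Let $0<s<\delta$ and $\epsilon>0$. There is $C$ such that for all large $L$ there is $Z_L\subseteq\Gamma$ with $\#Z_L\ge e^{sL}$ and
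\[
|z|\le L,\qquad\ell(z)\le\epsilon L,\qquad|z|_\Gamma\le CL\qquad(z\in Z_L),
\]
and such that each unit ball contains $zo$ for at most $C$ elements $z\in Z_L$.
\end{lemma}
\begin{proof}
Let $s<s'<\delta$. For arbitrarily large $R$, at least $e^{s'R}$ elements of $\rho^{-1}(V)$ have $R\le|z|\le R+1$. Apply Lemma \ref{L:pingpong} to them. On the resulting set $Z'$ we have $|z|\le R+C'$ and $\ell(z)\le C'$, with $C'$ independent of $R$. Fix a large such $R$ and let $Z_L$ consist of the words in $Z'$ of length $\lfloor L/(R+C')\rfloor$. The arcs $wI$ for these words $w$ are disjoint, so the words are distinct elements. If $wo$ is within distance $1$ of $x$ then $wI$ has visual measure at least $c$ seen from $x$, which gives the last assertion.
\end{proof}

\begin{lemma}\label{L:positive}
If $H$ is not discrete then $\delta>0$.
\end{lemma}
\begin{proof}
There are distinct $u_j\in\Gamma$ with $\rho(u_j)\to1$. Then $|u_j|\to\infty$, and we may assume $u_j^\pm\to\xi^\pm$. Choose $\gamma_1,\gamma_2\in\Gamma$ so that the sets $\{\xi^\pm\}$, $\{\gamma_1\xi^\pm\}$ and $\{\gamma_2\xi^\pm\}$ are disjoint. Let $I$ be a closed arc which avoids $\xi^-$ and has both $\gamma_i\xi^+$ in its interior. For large $j$, the two elements $z_i=\gamma_iu_j\gamma_i^{-1}u_j$ map $I$ to disjoint subsets of $I$, so they generate a free semigroup. Also $\rho(z_i)\to1$. So, given $\epsilon>0$, we may fix $j$ such that words of length $n$ in the $z_i$ have $\ell\le\epsilon n+C$. Taking $C_0\epsilon<\log2$ in \eqref{E:count} gives $\delta>0$.
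\end{proof}

\subsection{The Diophantine Property}

When $H$ is a semisimple Lie group, the next statement and the commutator argument proving it are due to Machado and Yifrach \cite{MY}.

\begin{proposition}\label{P:dioph}
If $\delta>0$ then there is $C$ such that $\|u\pm1\|\ge e^{-C|u|_\Gamma}$ for all $u\in\Gamma\setminus\{1\}$.
\end{proposition}
\begin{proof}
Let $E$ be a finite generating set containing $1$, and let $n=|u|_\Gamma$. Choose identity neighborhoods $U_0\subseteq\SL_2(\R)$ and $V_0=V_0^{-1}\subseteq H$ such that the graph of $\rho$ meets $U_0\times V_0^4$ trivially.

If $h\in V^m$ then $hVh^{-1}\subseteq V^{2m+1}$, so $V$ is covered by $C^{m+1}$ left translates of $h^{-1}V_0h$. Take a common refinement of these covers for $h\in\rho(E\cup uE)$. It follows that $\{\ell\le\epsilon L\}$ is covered by $e^{C_0\epsilon L+Cn}$ sets $W$ such that $hW^{-1}Wh^{-1}\subseteq V_0^2$ for all these $h$.

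Apply Lemma \ref{L:horizontal} with $C_0\epsilon<s$ and with $L$ a large multiple of $n$. Two distinct $z,z'\in Z_L$ have images in the same $W$. Put $y_f=fz^{-1}z'f^{-1}$ for $f\in E$. Then
\[
\rho([u,y_f])\in V_0^4\qquad\text{and}\qquad\|[u,y_f]-1\|\le Ce^{2L}\|u\pm1\|,
\]
the latter provided $\|u\pm1\|\le1$. If $\|u\pm1\|\le ce^{-2L}$ then $u$ commutes with every $y_f$. In $\SL_2(\R)$, commuting noncentral elements have the same centralizer. So the centralizer of $u$ is normalized by $E$, hence by $\Gamma$, contradicting density.
\end{proof}

\section{Generic Products}

In this section $\|\cdot\|_v$ is the maximum of the $v$-absolute values of the entries in a fixed basis of $F^2$. An element is \textbf{hyperbolic at $v$} when its eigenvalues do not have absolute value one there.

\subsection{Elements Hyperbolic at Many Places}

\begin{lemma}\label{L:position}
Let $O\subseteq\SL_2(\R)$ be open and nonempty and let $N\ge1$. There are a finite $E\subseteq\Gamma\cap O$ and $c>0$ such that, given $N$ linear functionals $\phi_i$ on $M_2(F_{w_i})$ with $w_i\in P$, some $f\in E$ satisfies $|\phi_i(f)|_{w_i}\ge c\|\phi_i\|_{w_i}$ for all $i$.
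\end{lemma}
\begin{proof}
The set $\Gamma\cap O$ is Zariski dense, so it contains $3N+1$ elements any four of which form a basis of $M_2(F)$. For $c$ small, each inequality fails for at most three of them.
\end{proof}

\begin{proposition}\label{P:elements}
There are $g_0,g_1\in\Gamma$ such that $g_0$ is hyperbolic at every place of $P$, while $g_1$ is hyperbolic at every place of $P'$ and fixes a point of $\HH^2$.
\end{proposition}
\begin{proof}
Let $O\subseteq\SL_2(\R)$ be an identity neighborhood and $v\in P'$. We claim that $\Gamma\cap O$ is unbounded at $v$. Suppose not, and let $u_j\in\Gamma$ tend to $1$ in $\SL_2(\R)$. Since $\Gamma$ spans $M_2(F)$, its traces are unbounded at $v$, so some $a\in\Gamma$ is hyperbolic at $v$. For each $m\in\mathbb Z$, eventually $a^mu_ja^{-m}\in O$. Hence the off-diagonal entries of $u_j$ in an eigenbasis of $a$ tend to $0$ at $v$. The same holds for a conjugate of $a$ sharing no eigenvector with $a$, so $\Ad(u_j)\to1$ at $v$.

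Therefore $\Ad:\Gamma\to\mathrm{GL}_3(F_v)$ extends to a continuous homomorphism on $\SL_2(\R)$. If $v$ is nonarchimedean this is trivial by connectedness, which is absurd. If $v$ is archimedean, it is an irreducible three-dimensional representation, hence the adjoint one. Then the embedding $v$ fixes $(\operatorname{tr}\gamma)^2-1$ for all $\gamma$, so $v$ is distinguished. This proves the claim.

By Lemma \ref{L:position}, for any $\gamma,\gamma'$ there is $f$ in a fixed finite subset of $\Gamma\cap O$ with $\|\gamma f\gamma'\|_v\ge c\|\gamma\|_v\|\gamma'\|_v$ for all $v\in P'$. So $\Gamma\cap O^{2\#P'}$ contains elements $\gamma$ which are arbitrarily large at all places of $P'$ at once. Take $O$ small and choose an open set $O'$ such that $O^{2\#P'}O'$ consists of hyperbolic, respectively elliptic, elements. By Lemma \ref{L:position}, some $f\in\Gamma\cap O'$ has $|\operatorname{tr}(\gamma f)|_v\ge c\|\gamma\|_v$ for all $v\in P'$. Then $\gamma f$ serves as $g_0$, respectively $g_1$.
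\end{proof}

\subsection{Recovering the Factors of a Product}

Let $(g,Q)$ be $(g_0,P)$ or $(g_1,P')$, and use a basis $e_1,e_2$ in which $g=\mathrm{diag}(\alpha,\alpha^{-1})$. Call $Q$ \textbf{full} when it contains every place of $P$ that takes part in the product formula. So $P$ is always full, and $P'$ is full in the transcendental case.

\begin{definition}
An element $y\in\Gamma$ is \textbf{$c$-generic} when all four of its entries have absolute value at least $c\|y\|_v$, for every $v\in Q$. A \textbf{$(c,M)$-word} is a product $y_1g^{\pm M}y_2\cdots g^{\pm M}y_r$, with $r\ge1$ and arbitrary signs, in which the $y_i$ are $c$-generic.
\end{definition}

Applying Lemma \ref{L:position} first to the rows and then to the entries gives $c_*>0$ and $C$ such that:
\begin{equation}\label{E:generic}
\text{for all $\gamma\in\Gamma$ there are $f,f'$ with $|f|_\Gamma,|f'|_\Gamma\le C$ such that $f\gamma f'$ is $c_*$-generic.}
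\end{equation}

\begin{proposition}\label{P:decode}
Let $0<c<1$. Let $\mathcal X\subseteq\Gamma$ be a finite set of $c$-generic elements $x$ for which the products $x_{11}x_{22}$ are distinct. There is $C$ such that the following hold for all large $M$. Here $y,y',w,w'$ are $c$-generic and $c\le\|y\|_v/\|y'\|_v\le c^{-1}$ for $v\in Q$.
\begin{enumerate}
\item[(i)] Every $(c,M)$-word is $\frac{c^2}4$-generic and has norm at least $\prod_i\|y_i\|_v$ at each $v\in Q$.
\item[(ii)] If $yg^Mw=y'g^Mw'$ then $\gamma=y'^{-1}y$ satisfies $\|\gamma\|_v\le C$ for $v\in Q$. If $Q$ is full then $\gamma$ is diagonal.
\item[(iii)] If $Q$ is full, $x,x'\in\mathcal X$ and $yg^Mxg^Mw=y'g^Mx'g^Mw'$, then $y=y'$ and $x=x'$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $v\in Q$ and omit it from the notation.

(i) Call a vector balanced when the ratio of its coordinates has absolute value in $[c/2,2/c]$. If $u$ is balanced and $M$ is large then the direction of $g^{\pm M}u$ is very close to $e_1$ or $e_2$. So $y_ig^{\pm M}u$ agrees with a large multiple of a column of $y_i$, up to a small relative error in each coordinate. It is therefore balanced and has norm at least $\|y_i\|\|u\|$. By induction the columns of a word are balanced and the norm bound holds. By transposition the rows are balanced too.

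(ii) Suppose $|\alpha|>1$; the other case is symmetric. The vectors $g^Mwe_1$ and $g^Mw'e_1$ are proportional to $e_1+te_2$ and $e_1+t'e_2$, where $|t|,|t'|\le c^{-1}|\alpha|^{-2M}$. Thus $u=y(e_1+te_2)$ and $y'(e_1+t'e_2)$ span the same line.

Measure the distance between the lines through $a$ and $b$ by $|\det(a,b)|/\|a\|\|b\|$, which is a metric up to a constant factor. We have $|\det(u,ye_j)|\le1$, while $u$ and $ye_j$ have norm at least $c\|y\|/2$. So each $ye_j$ is within $C\|y\|^{-2}$ of the line through $u$. Likewise each $y'e_i$ is within $C\|y'\|^{-2}$ of that line. Hence $|\det(y'e_i,ye_j)|\le C$, and up to sign these determinants are the entries of $\gamma$.

Since $\gamma(e_1+te_2)$ is proportional to $e_1+t'e_2$,
\[
|\gamma_{21}|=|t'(\gamma_{11}+t\gamma_{12})-t\gamma_{22}|\le C|\alpha|^{-2M}.
\]
Suppose $Q$ is full. By the product formula for $\alpha$, among the places of $Q$ taking part in it there is one with $|\alpha|>1$ and one with $|\alpha|<1$. At the first, $\gamma_{21}$ is arbitrarily small for large $M$. The product of its absolute values at all other places is bounded independently of $M$. So $\gamma_{21}=0$, and the second place gives $\gamma_{12}=0$.

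(iii) By (i) and (ii), the latter with a smaller $c$, the element $\gamma=y'^{-1}y$ is diagonal and bounded on $Q$. So $(\gamma x)g^Mw=x'g^Mw'$. Here $\gamma x$ is generic and has norm comparable to that of $x'$, with constants independent of $M$. By (ii) again, $x'^{-1}\gamma x$ is diagonal. Then $x_{11}x_{22}=x'_{11}x'_{22}$, so $x=x'$. As $x$ has no zero entry and both $\gamma$ and $x^{-1}\gamma x$ are diagonal, $\gamma=\pm1$. Since $\Gamma$ is torsion-free, $\gamma=1$.
\end{proof}

\subsection{Equidistributed Products}

\begin{proposition}\label{P:equi}
Suppose $\delta>0$. There is $C$ with the following property. Let $n\ge2$ and let $Z\subseteq\Gamma$ be nonempty with $|z|_\Gamma\le n$ on $Z$. Then there are a set $\mathcal A$ of elements of the form $fzf'$, with $z\in Z$ and $|f|_\Gamma,|f'|_\Gamma\le C$, and a number $\chi>0$, satisfying
\[
h:=\log\#\mathcal A\ge\log\#Z-C\log n,\qquad\min_Z|z|-C\le\chi\le\max_Z|z|+C,
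\]
and there are sets $A_j$ of products of $j$ elements of $\mathcal A$ such that, as $j\to\infty$:
\begin{enumerate}
\item[(i)] $\#A_j\ge\frac12e^{hj}$, and $|a|=\chi j+o(j)$ uniformly on $A_j$;
\item[(ii)] each unit ball contains $ao$ or $a^{-1}o$ for at most $e^{(h-\min(h,\chi))j+o(j)}$ elements $a\in A_j$.
\end{enumerate}
\end{proposition}
\begin{proof}
Use $(g,Q)=(g_0,P)$. By density, choose a finite set $\mathcal X$ of elements with nonzero entries and distinct $x_{11}x_{22}$, such that $\mathcal X^{-1}\mathcal X$ contains two hyperbolic elements of $\SL_2(\R)$ with no common fixed point. Fix a small $c$ and then a large $M$.

By \eqref{E:generic} and the pigeonhole principle, there is a set $Y\subseteq fZf'$ of at least $n^{-C}\#Z$ elements which are $c_*$-generic and whose norms at each $v\in P$ agree up to a factor $2$. Put $\mathcal A=Yg^M\mathcal Xg^M$. Distinct words of length $j$ in $\mathcal A$ are distinct elements: append a generic element on the right and apply Proposition \ref{P:decode}(iii) repeatedly. So the random walk on $\mathcal A$ has entropy $h$. Let $\chi$ be its drift. The upper bound on $\chi$ is clear, and the lower bound is Proposition \ref{P:decode}(i) at a distinguished place.

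The group generated by $\mathcal A$ contains a conjugate of $\mathcal X^{-1}\mathcal X$. So Theorem \ref{T:HS} applies, by Proposition \ref{P:dioph}. Let $\xi=\lim w_jo$. As the steps are bounded, almost surely $\xi$ is within $e^{-\chi j+o(j)}$ of $w_j^+$. Let $I(w)$ be the arc of radius $e^{-(\chi-\epsilon_j)j}$ about $w^+$, where $\epsilon_j\to0$ slowly enough. With probability tending to one,
\[
\big||w_j|-\chi j\big|\le\epsilon_jj,\qquad\xi\in I(w_j),\qquad\nu(100I(w_j))\le e^{-\min(h,\chi)j+o(j)}.
\]
Keep those words $w$ for which this event has conditional probability at least $\frac12$ given $w_j=w$. They form a proportion tending to one. If $N$ of them send $o$ into the same unit ball then their arcs $I(w)$ lie in a single arc $100I(w_0)$, so $\frac12Ne^{-hj}\le\nu(100I(w_0))$. This is (ii) for the points $ao$. Apply the same argument to $\mathcal A^{-1}$, which has the same entropy and drift, and intersect the two sets of words.
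\end{proof}

\subsection{Bridges}

We will join two long products by a short vertical element, without cancellation at the places of $P'$. Here genericity refers to $(g,Q)=(g_1,P')$.

\begin{proposition}\label{P:bridge}
There is $C$ and, for each $i\ge1$, a set $\mathcal B_i\subseteq\Gamma$ of $2^i$ elements $t$ with $|t|\le C$ and $|t|_\Gamma\le Ci$, having the following property. Let $t\ne t'$ be in $\mathcal B_i$. Let $a,a',b,b'$ be $c_*$-generic, with $\frac12\le\|a\|_v/\|b\|_v\le2$ for $v\in P'$, and suppose
\[
a\,tt'^{-1}a'^{-1}=b\,tt'^{-1}b'^{-1}.
\]
Then $\|b^{-1}a\|_v\le C$ for all $v\in P'$. In the transcendental case, $a=b$.
\end{proposition}
\begin{proof}
Let $o'\in\HH^2$ be fixed by $g$. Choose a finite $E\subseteq\Gamma$ such that every point of the unit ball about $o'$ is within distance $1$ of $fo'$ for at least two $f\in E$. By Zariski density we may also arrange that the elements of $E$, and the quotients $ff'^{-1}$ for $f\ne f'$ in $E$, have no zero entry. Fix $x\in E$, a small $c$ and a large $M$.

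Choosing $f_1,f_2,\dots$ in turn, we obtain $2^i$ sequences in $E$ for which $g^Mf_1\cdots g^Mf_i$ moves $o'$ by at most $1$. Let $\mathcal B_i$ consist of the elements $g^Mxg^Mf_1\cdots g^Mf_i$. For two different sequences, canceling the longest common suffix gives
\[
tt'^{-1}=g^Mxg^M\,w\,g^{-M}x^{-1}g^{-M}
\]
where $w$ is a $(c,M)$-word. By Proposition \ref{P:decode}(i), $w$ is generic, so $t\ne t'$. The remaining assertions are parts (ii) and (iii) of that proposition, with $\mathcal X=\{x\}$.
\end{proof}

\section{The Jump of the Critical Exponent}

\subsection{Counting Coincidences}

\begin{lemma}\label{L:Lp}
In the algebraic case, let $\theta=\max(\dar,\frac12)$, let $\tau>(2\theta-1)^2$ and let $W\subseteq H_S$ be compact. For $x\in\HH^2$, let $m_R(x)$ be the number of $\gamma\in\Gamma\cap(G_1\times W)$ with $\gamma x\in B_R$. Then there is $c>0$ such that, for large $R$,
\[
\vol\{x\in B_R:m_R(x)>e^{\tau R}\}\le e^{(1-c)R}.
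\]
\end{lemma}
\begin{proof}
Let $(P_t)$ be the heat semigroup along $\HH^2$ on $Y=\Gamma\backslash(\HH^2\times H_S)$. By Lemma \ref{L:spectrum}(i), the Laplacian along $\HH^2$ has spectrum in $[\lambda,\infty)$ where $\lambda=\theta(1-\theta)$. For $1<p\le2$ and $u=P_tf\ge0$, the Stroock--Varopoulos computation gives
\[
\frac d{dt}\int u^p=-\frac{4(p-1)}p\int|\nabla u^{p/2}|^2\le-\frac{4\lambda(p-1)}p\int u^p .
\]
Let $W_0$ be a compact identity neighborhood in $H_S$ and $W'=W_0\cup WW_0$. Let $f_R$ be the function on $Y$ obtained by summing the $\Gamma$-translates of the indicator of $B_R\times W'$. Then $f_R(x,h)\ge m_R(x)$ for $h\in W_0$. The heat kernel of $\HH^2$ at time $R$ is at least $cR^{-1}e^{-R}$ at distances up to $R+1$ \cite[Theorem 3.1]{DM}. So $f_R\le CRe^RP_Rf_1$. Unfolding,
\[
\vol(W_0)\int_{B_R}m_R^{p-1}\le\int_Yf_R^p\le CR^p\exp\Big(R+(p-1)\Big(1-\frac{4\lambda}p\Big)R\Big).
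\]
Since $1-4\lambda=(2\theta-1)^2$, we have $1-4\lambda/p<\tau$ for $p$ close to $1$. Now apply Markov's inequality.
\end{proof}

\subsection{The Horizontal Exponent}

\begin{theorem}\label{T:jump}
If $\delta>\frac12$ then $k$ is a number field and $\dar=1$.
\end{theorem}
\begin{proof}
Put $\tau=0$ in the transcendental case. In the algebraic case, let $\tau$ be any number greater than $(2\theta-1)^2$, where $\theta=\max(\dar,\frac12)$. We will show that
\begin{equation}\label{E:key}
2\delta-1\le\tau.
\end{equation}
This excludes the transcendental case and gives $\dar>\frac12$. We may then apply \eqref{E:key} to the discrete pair defining $\dar$. This yields $2\dar-1\le(2\dar-1)^2$, so $\dar=1$.

\emph{Step 1: a normalized length.} Fix $\frac12<s<\delta$ and a small $\epsilon>0$. For $\eta>0$, let $\beta_\eta$ be the upper exponential growth rate in $n$ of
\[
\#\{\gamma:|\gamma|\le1,\ \ell(\gamma)+\eta|\gamma|_\Gamma\le n\}.
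\]
By \eqref{E:count}, $\beta_\eta\le C_0$. By Proposition \ref{P:bridge} and \eqref{E:correct}, $\beta_\eta>0$. Put $\ell'=\beta_\eta(\ell+\eta|\cdot|_\Gamma)$. Take the sets $Z_L$ of Lemma \ref{L:horizontal} with $\epsilon/2C_0$ in place of $\epsilon$, and then fix $\eta$ so small that $\ell'\le\epsilon L$ on $Z_L$. The function $\ell'$ is symmetric and subadditive. By construction, the sets $\mathcal V(n)=\{\gamma:|\gamma|\le1,\ \ell'(\gamma)\le n\}$ satisfy
\begin{equation}\label{E:normal}
\limsup_{n\to\infty}\frac1n\log\#\mathcal V(n)=1 .
\end{equation}

\emph{Step 2: going out.} Fix a large $L$ with $\#\mathcal V(L)\ge e^{(1-\epsilon)L}$ and let $Z=Z_L\mathcal V(L)$. The product map is boundedly many to one, and the elements of $Z$ have word length $O(L)$. Proposition \ref{P:equi} gives $\mathcal A$, $h$, $\chi$ and $A_j$ with
\[
h\ge(1+s-2\epsilon)L,\qquad\chi\le(1+\epsilon)L<h,\qquad\ell'\le(1+2\epsilon)L\ \text{ on }\mathcal A .
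\]
From now on $j\to\infty$. Apply \eqref{E:generic} for $(g_1,P')$ to the elements of $A_j$, and use the pigeonhole principle. We obtain a set $A\subseteq fA_jf'$ of $e^{hj-o(j)}$ elements which are $c_*$-generic and whose norms at each $v\in P'$ agree up to a factor $2$. For some $R=\chi j+o(j)$, all the points $a^{-1}o$ with $a\in A$ lie in $B_{R-1}$, and
\begin{equation}\label{E:spread}
\text{each unit ball contains $a^{-1}o$ for at most $e^{-R+o(j)}\#A$ elements $a\in A$.}
\end{equation}

\emph{Step 3: discarding coincidences.} Call $b\in A$ a \emph{relative} of $a\in A$ when they satisfy the conclusion of Proposition \ref{P:bridge}. In the transcendental case, $a$ is its only relative. In the algebraic case, $\gamma=b^{-1}a$ has image in a fixed compact set $W\subseteq H_S$ and sends $a^{-1}o$ to $b^{-1}o$. So the number of relatives of $a$ is at most $m_R(x)$ for every $x$ within distance $1$ of $a^{-1}o$. By Lemma \ref{L:Lp} and \eqref{E:spread}, the elements with more than $e^{\tau R}$ relatives form a proportion at most $e^{-cR+o(j)}$ of $A$. We discard them.

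\emph{Step 4: coming back.} Let $\mathcal B=\mathcal B_i$. The points $(at)^{-1}o$, for $(a,t)\in A\times\mathcal B$, lie in $B_{R+C}$. Partition this ball into at most $Ce^R$ cells of diameter at most $1$. By Cauchy--Schwarz, at least $ce^{-R}(\#A)^2(\#\mathcal B)^2$ quadruples $(a,t,a',t')$ have $(at)^{-1}o$ and $(a't')^{-1}o$ in the same cell. By \eqref{E:spread}, at most $e^{-R+o(j)}(\#A)^2\#\mathcal B$ of them have $t=t'$, where the $o(j)$ does not depend on $i$. So we can choose $i=o(j)$ such that at least half of the quadruples have $t\ne t'$.

Hence there are fixed $t\ne t'$ such that
\[
|a\,tt'^{-1}a'^{-1}|\le1
\]
for at least $\frac c2e^{-R}(\#A)^2$ pairs $(a,a')$. By Proposition \ref{P:bridge}, the product determines $a$ up to its relatives, and then it determines $a'$. So there are at least $e^{2hj-(1+\tau)\chi j-o(j)}$ distinct products. They all lie in $\mathcal V(2(1+2\epsilon)Lj+o(j))$. By \eqref{E:normal},
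\[
2(1+s-2\epsilon)-(1+\tau)(1+\epsilon)\le2(1+2\epsilon).
\]
Letting $\epsilon\to0$ and $s\to\delta$ gives \eqref{E:key}.
\end{proof}

\subsection{The Vertical Exponent}

We now exchange the roles of the factors: the cancellation takes place in $H$, and the products are distinguished on the circle.

\begin{theorem}\label{T:vertical}
Suppose that $0<\delta\le\frac12$ and that $\{\ell\le n\}$ is covered by $e^{n+o(n)}$ translates of $V$. Then for every $C'$,
\[
\limsup_{n\to\infty}\frac1n\log\#\{\gamma:|\gamma|\le C',\ \ell(\gamma)\le n,\ |\gamma|_\Gamma\le C'n\}\le\frac12 .
\]
\end{theorem}
\begin{proof}
Let $Z'$ be a set of $N$ elements satisfying both conclusions of Lemma \ref{L:pingpong}, with $|z|\le R'$ and $\ell(z)\le n'$ on $Z'$. We claim that
\begin{equation}\label{E:back}
\log N\le\max\big(n',\ \delta R'+\tfrac12n'\big).
\end{equation}
By Cauchy--Schwarz, at least $N^{2i}e^{-n'i-o(i)}$ pairs of words $w,w'$ of length $i$ in $Z'$ have $\rho(ww'^{-1})\in V^2$. Remove the longest common suffix of such a pair, leaving words of length $t$. If $t\ge1$ then $\gamma=ww'^{-1}=uzz'^{-1}u'^{-1}$, with $z\ne z'$ and with $u,u'$ of length $t-1$. Since $z'^{-1}J$ is disjoint from $z^{-1}J$, we have $zz'^{-1}J\subseteq I$, so $\gamma J\subseteq uI$. Thus $\gamma$ and $t$ determine $u$, and symmetrically $u'$. As $|\gamma|\le2tR'$, the number of pairs is at most
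\[
C_\epsilon\sum_{t=0}^iN^{i-t+2}e^{2(\delta+\epsilon)tR'}
\]
for every $\epsilon>0$. Letting $i\to\infty$ gives $N^2e^{-n'}\le\max(N,e^{2\delta R'})$, which is \eqref{E:back}.

Now suppose that the set $\mathcal V$ in the statement has at least $e^{\beta n}$ elements for arbitrarily large $n$, where $\beta>\frac12$. Fix a small $\epsilon>0$, then a large such $n$, and put $L=10n/\delta$. Take $Z_L$ from Lemma \ref{L:horizontal} with $s=\delta-\epsilon$, and delete its $O(e^{5n})$ elements with $|z|\le5n$. Proposition \ref{P:equi}, applied to $Z_L\mathcal V$, gives $\mathcal A$ with
\[
h\ge(\delta-2\epsilon)L+\beta n,\qquad4n\le\chi\le(1+\epsilon)L,\qquad\ell\le n+2\epsilon L\ \text{ on }\mathcal A .
\]
Apply Lemma \ref{L:pingpong} to the largest subset of $A_j$ on which $|a|$ varies by at most $1$. This gives $Z'$ with
\[
\log N\ge\min(h,\chi)j-o(j),\qquad R'=\chi j+o(j),\qquad n'=(n+2\epsilon L)j+o(j).
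\]
By \eqref{E:back},
\[
\min(h,\chi)\le\max\big(n+2\epsilon L,\ \delta\chi+\tfrac12n+\epsilon L\big).
\]
For $\epsilon$ small, $\chi$ exceeds the right-hand side because $\chi\ge4n$ and $\delta\le\frac12$. So does $h$, because $\delta L=10n$ and $\beta>\frac12$. This is a contradiction.
\end{proof}

\section{From Exponent One to Finite Covolume}

Throughout this section, $k$ is a number field and $\dar=1$. We write $1$ for the place $v_1$. Let $X=X_1\times X_H=\prod_{v\in S}X_v$, with the sum of the metrics. Write $|x|=d(o,x)$ and identify each $X_v$ with its slice through $o$. The function
\[
D(x)=d(x,\Gamma o)
\]
is $\Gamma$-invariant and $1$-Lipschitz. Let $\delta_v$ be the exponent of Lemma \ref{L:spectrum} for $\Gamma<G_S$ and the factor $G_v$, so that $\delta_1=1$.

The group $\Gamma$ is dense in every $G_v$. Indeed, infinitely many of its elements are bounded in $H_S$, so its closure in $G_v$ has a nonzero Lie algebra. This Lie algebra is $\Ad(\Gamma)$-invariant. Since $\Gamma$ is Zariski dense and the traces of $\Ad(\Gamma)$ generate $k$, it is all of $\mathfrak{sl}_2(k_v)$. So the closure is open and unbounded, hence equal to $G_v$. Thus Theorem \ref{T:expansion} applies at every $v\in S$.

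\subsection{Concentration on Spheres}

\begin{definition}
The \textbf{depth} of the sphere of radius $R$ in $X_v$ is
\[
\Phi_v(R)=\min\big\{r\ge1:\sigma^v_R\{D\le r\}\ge e^{-r}\big\}.
\]
\end{definition}

Clearly $\Phi_v(R)\le R+1$. If $\delta_v=1$ then $\Phi_v(R)=o(R)$, by Lemma \ref{L:spectrum}(ii).

\begin{lemma}\label{L:conc}
There is $C_1\ge1$ such that $\sigma^v_R\{D>C_1r\}\le e^{-r}$ whenever $r\ge\Phi_v(R)$. Moreover, for each $C$ there is $C'$ such that, for these $r$, the set
\[
\big\{x\in X_v:\big||x|-R\big|\le C,\ D(x)>C_1r+C'\big\}
\]
is covered by at most $C'e^{R-r}$ unit balls.
\end{lemma}
\begin{proof}
Let $\xi(R)$ be the point at distance $R$ on the ray from $o$ to $\xi\in\partial X_v$, and let $E_r=\{\xi:D(\xi(R))\le r\}$. Let $T$ be as in Theorem \ref{T:expansion}. For $t\in T$, the point $t\cdot\xi(R)\in X$ is within a bounded distance of $(t\xi)(R)$, since asymptotic rays do not diverge. Hence $TE_r\subseteq E_{r+C}$, with $C$ independent of $R$. Start from $m_v(E_r)\ge e^{-r}$. Then $O(r)$ applications of $T$ raise the measure above $\frac12$, and $O(r)$ more bring the measure of the complement below $e^{-r}$.

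For the second assertion, each point of the given set casts a shadow of measure at least $ce^{-R}$ which is disjoint from $E_{C_1r}$. The shadows of a $1$-separated set of such points overlap boundedly.
\end{proof}

\subsection{Equidistribution in the Ambient Lattice}

\begin{lemma}\label{L:ambient}
There is $\kappa$ with the following property. For every compact $W\subseteq H_S$ there is $C$ such that, for all $x,x'\in X_H$ and $L\ge\kappa|x|$,
\[
\#\{\gamma\in\Delta\cap(G_1\times W):|\gamma|_1\le L,\ d(\gamma x,x')\le1\}\le Ce^{L-|x|}.
\]
\end{lemma}
\begin{proof}
We may assume $|x'|\le|x|+C_W$. Fix a small identity neighborhood in $G_S$ which injects into $\Delta\backslash G_S$, and let $O$ consist of its elements which move $x$ and $x'$ by at most $1$. Then $\vol(O)\ge c_We^{-\kappa_0|x|}$, with $\kappa_0$ independent of $W$.

If $\gamma$ is counted then $O^{-1}\gamma O\subseteq\Omega=\{|g|_1\le L+2\}\times W'$. Here $W'$ is the set of $h$ with $d(hx,x')\le3$ in a fixed compact enlargement of $W$ which is left invariant under $\prod_{v\ne1}K_v$. Averaging over that compact group shows $\vol(W')\le C_We^{-|x|}$.

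As $\Delta$ is a congruence lattice, $G_1$ has a spectral gap on $L^2_0(\Delta\backslash G_S)$, by the Jacquet--Langlands correspondence and \cite{GJ}. So the average over $\Omega$ has norm at most $Ce^{-cL}$ there. If $f$ is the indicator of the image of $O$ and $N$ is the number to be bounded, then
\[
N\vol(O)^2\le\int_\Omega\langle\pi(g)f,f\rangle\,dg\le C\vol(\Omega)\big(\vol(O)^2+e^{-cL}\vol(O)\big).
\]
Take $\kappa=\kappa_0/c$.
\end{proof}

In the next two proofs, $\epsilon>0$ is fixed, $n$ is large and $L$ is a fixed multiple of $n$. By Lemma \ref{L:spectrum}(ii), there is a set
\begin{equation}\label{E:Sigma}
\Sigma\subseteq\Gamma\cap(G_1\times W_\epsilon),\qquad\#\Sigma\ge e^{L-\epsilon n},\qquad\big||z|_1-L\big|\le C_\epsilon\ \text{ on }\Sigma,
\end{equation}
with $W_\epsilon$ compact. Constants implicit in $O(\epsilon n)$ do not depend on $\epsilon$.

\begin{proposition}\label{P:allone}
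$\delta_v=1$ for every $v\in S$.
\end{proposition}
\begin{proof}
Let $x=g_1^jo\in X_H$ with $j$ large, and put $n=|x|$ and $L=\kappa n$. Then $|x_v|\ge cn$ for each $v\ne1$, while $g_1^j$ is bounded in $G_1$. For $z\in\Sigma$, invariance of $D$ gives
\[
D(o,zx)=D\big(g_1^{-j}z^{-1}o,\,o\big).
\]
The points $g_1^{-j}z^{-1}o\in X_1$ are within a bounded distance of the sphere of radius $L$, and a unit ball contains boundedly many of them. Apply Lemma \ref{L:conc} at the place $1$ with $r=2\epsilon n$. All but $C_\epsilon e^{L-2\epsilon n}$ elements of $\Sigma$, hence at least half of them, have $D(o,zx)=O(\epsilon n)$. By Lemma \ref{L:ambient}, the unit balls about the corresponding points $zx$ cover a volume at least $c_\epsilon e^{n-\epsilon n}$.

Let $\beta_v$ be the normalized Haar measure on $\{g\in G_v:|g|_v\le|x_v|+C_\epsilon\}$, with $C_\epsilon$ large, and let $\beta=\prod_{v\ne1}\beta_v$. The support of $\beta$ has volume $\asymp_\epsilon e^n$. Let $f,f'\in L^2(\Gamma\backslash G_S)$ be the indicators of $\{g:D(go)\le1\}$ and $\{g:D(go)\le C\epsilon n\}$, for a suitable $C$. We have shown that $\langle\pi(\beta)f',f\rangle\ge c_\epsilon e^{-\epsilon n}$, while $\|f'\|\le e^{O(\epsilon n)}$. So
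\[
\|\pi(\beta_v)\|\ge\|\pi(\beta)\|\ge e^{-O(\epsilon n)}.
\]
Since $\epsilon$ is arbitrary and $|x_v|\ge cn$, Lemma \ref{L:spectrum}(i) gives $\delta_v=1$.
\end{proof}

\subsection{Halving the Depth}

A \textbf{horizontal step of length $L$} replaces $(y_1,y_H)\in X$ by $(y_1',y_H)$, where $y_1'$ is uniform on the circle of radius $L$ about $y_1$. This Markov chain commutes with $\Gamma$.

\begin{proposition}\label{P:return}
There are $C_2$ and $\kappa'$ such that the following holds for every small $\epsilon>0$ and all $n\ge n(\epsilon)$. Starting from any $y$ with $D(y)\le n$, a sequence of $\#S-1$ horizontal steps of length $\kappa'n$ ends in $\{D\le C_2\epsilon n\}$ with probability at least $e^{-C_2\epsilon n}$.
\end{proposition}
\begin{proof}
We may translate the current point by $\Gamma$ at any time. By \eqref{E:correct} we may assume that $|y_1|\le1$ and $|y_H|\le C_3n$. Put $L=\kappa'n$ with $\kappa'=2C_3\kappa$. We describe one step, starting from any point with $|y_1|\le1$ and $|y_H|\le2C_3n$, which makes a chosen coordinate $v\ne1$ small.

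By Proposition \ref{P:allone}, $\Phi_v(|y_v|)\le\epsilon n$ for large $n$. Apply Lemma \ref{L:conc} at $v$ with $r=2\epsilon n$, and let $\Sigma$ be as in \eqref{E:Sigma}. The points $zy_v\in X_v$ with $z\in\Sigma$ and $D(zy_v)>3C_1\epsilon n$ lie in at most $C_\epsilon e^{|y_v|-2\epsilon n}$ unit balls. By Lemma \ref{L:ambient}, each ball accounts for at most $C_\epsilon e^{L-|y_v|}$ elements $z$. So for at least half of the $z\in\Sigma$ there is $\gamma\in\Gamma$ such that $\gamma o$ is within $3C_1\epsilon n$ of the point $zy_v$ of the slice $X_v$.

With probability at least $c_\epsilon e^{-\epsilon n}$, the new coordinate $y_1'$ is within $C_\epsilon+2$ of $z^{-1}o$ for one of these $z$. In that event the point $\gamma^{-1}z(y_1',y_H)$ has coordinates of size $O(\epsilon n)$ at $1$ and at $v$, and of size at most $|y_w|+O(\epsilon n)$ at each other place $w$. Using \eqref{E:correct}, we restore the condition $|y_1|\le1$ at a cost of $O(\epsilon n)$ in each coordinate.

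Perform this step once for each $v\ne1$. For $\epsilon$ small the condition $|y_H|\le2C_3n$ persists, and at the end all coordinates have size $O(\epsilon n)$.
\end{proof}

\begin{theorem}\label{T:one}
If $k$ is a number field and $\dar=1$ then $[\Delta:\Gamma]<\infty$.
\end{theorem}
\begin{proof}
Fix a small $\epsilon$ with $C_1C_2\epsilon\le\frac14$. Suppose that $\Phi_1(R)=n$ exceeds a large constant $n_*$. By Lemma \ref{L:conc}, a horizontal step of length $R$ from $o$ ends in $\{D\le C_1n\}$ with probability at least $\frac12$. Follow it by the steps of Proposition \ref{P:return}, with $C_1n$ in place of $n$. The final point lies in $\{D\le n/2\}$ with probability at least $e^{-n/2}$. Its law is rotation invariant in $X_1$, so it is an average of measures $\sigma^1_{R'}$ with $|R'-R|\le Cn$. Therefore
\[
\Phi_1(R')\le\tfrac12\Phi_1(R)\quad\text{for some $R'$ with}\quad|R'-R|\le C\Phi_1(R).
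\]
Iterating, we reach a radius of depth at most $n_*$ within $2C\Phi_1(R)$ of $R$. Since $\Phi_1(R)=o(R)$, there are arbitrarily large radii of depth at most $n_*$.

Let $f,f'\in L^2(\Gamma\backslash G_S)$ be the indicators of $\{D\le1\}$ and $\{D\le n_*+2\}$. Along these radii, $\langle\pi(\sigma^1_R)f',f\rangle$ is bounded away from zero. By the Howe--Moore theorem, $L^2(\Gamma\backslash G_S)$ contains a nonzero $G_1$-invariant vector $\psi$. It is a left $\Gamma$-invariant function on $H_S$, and after a right convolution we may take it to be continuous.

Choose an open identity neighborhood $O\subseteq H_S$ and a nonempty open set $U\subseteq G_S$ with disjoint $\Delta$-translates, such that $|\psi|\ge c$ on $(G_1\times O)U$. As $\psi$ is square-integrable, $\Delta\cap(G_1\times O)$ meets only finitely many cosets $\Gamma\gamma$. By strong approximation, $\Delta$ is dense in $H_S$. So finitely many cosets of the closure of $\Gamma$ in $H_S$ cover $O$, and this closure is open. It contains $g_1$, hence the unipotent subgroups contracted by $g_1^{\pm1}$, and these generate $H_S$. Thus $\psi$ is constant, and $\Gamma$ has finite covolume in $G_S$.
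\end{proof}

\section{Discrete Subgroups of Product Groups}\label{S:final}

We now drop the standing assumptions on $\Gamma$.

\subsection{Arithmeticity and Commensurators}

\begin{theorem}\label{T:arith}
Let $H$ be a locally compact second countable group, $\Gamma<\SL_2(\R)$ a finitely generated dense subgroup and $\rho:\Gamma\to H$ a homomorphism with discrete graph. Suppose that for some compact $V\subseteq H$,
\[
\limsup_{R\to\infty}\frac1R\log\#\{\gamma\in\rho^{-1}(V):|\gamma|\le R\}>\frac12 .
\]
Then $\Gamma$ is $S$-arithmetic.
\end{theorem}
\begin{proof}
Pass to a finite index subgroup satisfying the standing assumptions and replace $H$ by the closure of its image. Then apply Theorems \ref{T:jump} and \ref{T:one}.
\end{proof}

\begin{corollary}\label{C:comm}
Let $\Lambda<\SL_2(\R)$ be a discrete subgroup with critical exponent greater than $\frac12$ and nondiscrete commensurator. Then every finite subset of the commensurator lies in a dense $S$-arithmetic subgroup of the commensurator. In particular, the traces of $\Lambda$ are algebraic.
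\end{corollary}
\begin{proof}
The commensurator is Zariski dense and nondiscrete, hence dense. The critical exponent of $\Lambda$ is the supremum of those of its finitely generated subgroups \cite{Su}. So the given finite set lies in a finitely generated dense subgroup $\Gamma$ of the commensurator for which $\Gamma\cap\Lambda$ has exponent greater than $\frac12$. Let $H$ be the closure of the image of $\Gamma$ in the permutation group of $\Gamma/(\Gamma\cap\Lambda)$. It is locally compact, and $\Gamma\cap\Lambda$ is the preimage of a compact open subgroup. So Theorem \ref{T:arith} applies.
\end{proof}

The corollary does not assert that $\Lambda$ is a lattice. It reduces Greenberg's question, for exponent greater than $\frac12$, to the Margulis--Zimmer conjecture on commensurated subgroups of $S$-arithmetic groups (see \cite{BFMV}).

\subsection{Discrete Subgroups of Semisimple Groups}

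\begin{theorem}\label{T:main}
Let $G=\PSL_2(\R)\times H$ where $H$ is a semisimple group. Let $\Gamma<G$ be a discrete subgroup which projects densely to $\PSL_2(\R)$ and to $H$. Then either $\Gamma$ is a lattice or $L^2(\Gamma\backslash G)$ is tempered.
\end{theorem}
\begin{proof}
Assume that $\Gamma$ is not a lattice. A dense subgroup of a semisimple group contains a finitely generated dense subgroup. So $\Gamma$ is an increasing union of finitely generated subgroups $\Gamma_j$ with dense projections, none of which is a lattice. The matrix coefficients on $\Gamma_j\backslash G$ coming from a function in $C_c(G)$ eventually agree, on any compact set, with the corresponding one on $\Gamma\backslash G$. So it is enough to treat finitely generated $\Gamma$.

The group $\Gamma\cap H$ is discrete and has dense normalizer in $H$, so it is trivial. Thus the preimage of the projection of $\Gamma$ in $\SL_2(\R)$, with its map to $H$, is a discrete pair. Passing to a finite index subgroup preserves density and enlarges $L^2(\Gamma\backslash G)$. So we may assume that $\Gamma$ lifts to $\SL_2(\R)$ and satisfies the standing assumptions. By Lemma \ref{L:positive}, $\delta>0$.

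\emph{The restriction to $\PSL_2(\R)$ is tempered.} Suppose $\delta>\frac12$. By Theorem \ref{T:arith}, $\Gamma$ is an irreducible lattice in $G_S$, and $\#S\ge2$. Its map to each simple factor $H_i$ of $H$ has Zariski dense unbounded image. By Margulis superrigidity \cite[Chapter VII]{Ma}, this map extends to a continuous homomorphism on $G_S$, which factors through one $G_{v(i)}$. The image is closed and dense, so $H_i\cong\PSL_2(k_{v(i)})$.

As $\Gamma$ is dense in $H$, the places $v(i)$ are distinct and do not exhaust $S$. As $\Gamma$ is discrete in $G$, strong approximation shows that together with $v_1$ they do exhaust $S$. So $G$ is the quotient of $G_S$ by its center and $\Gamma$ is a lattice in $G$, a contradiction. Hence $\delta\le\frac12$, and the restriction is tempered by Lemmas \ref{L:spectrum}(i) and \ref{L:CHH}.

\emph{The restriction to $H$ is tempered.} Suppose not, and take $\mu$ from Lemma \ref{L:CHH}. Choose $r$ with $\|\lambda_H(\mu)\|<r<\|\pi(\mu)\|$. Let $\Omega\subseteq\Gamma\backslash G$ be the image of a large compact set $U_1\times U$, with $U$ symmetric and bi-$K_H$-invariant, such that $T=1_\Omega\pi(\mu)1_\Omega$ has norm greater than $r$. The operator $T$ is self-adjoint and preserves positivity, so $\langle T^j1_\Omega,1_\Omega\rangle\ge r^j$ for large even $j$.

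This inner product is the measure of the set of $\mu$-trajectories of length $j$ which stay in $\Omega$. Lift such a trajectory to $G$, starting in $U_1\times U$. Its $i$th point lies in $\gamma_i(U_1\times U)$, where $\gamma_0=1$ and the $\gamma_i^{-1}\gamma_{i+1}$ lie in a fixed finite subset of $\Gamma$. Its first coordinate does not move. So $\gamma_j$ belongs to $\mathcal V_j=\{\gamma:|\gamma|\le C,\ |\gamma|_\Gamma\le Cj\}$, and
\[
r^j\le C\sum_{\gamma\in\mathcal V_j}(1_U*\mu^{*j}*1_U)(\rho(\gamma)).
\]
The value of $1_U*\mu^{*j}*1_U$ at $h$ is at most the value of $1_{U^2}*\mu^{*j}*1_{U^2}$ at any point of $UhU$. The latter function has $L^2$-norm at most $C\|\lambda_H(\mu)\|^j$, and $\vol(UhU)\asymp e^{\ell_H(h)}$. Therefore
\[
r^j\le C\|\lambda_H(\mu)\|^j\sum_{\gamma\in\mathcal V_j}e^{-\ell_H(\gamma)/2}.
\]
Since $\ell_H\le Cj$ on $\mathcal V_j$, there is $n\le Cj$ such that at least $e^{n/2+cj}$ elements of $\mathcal V_j$ have $\ell_H\le n$. By \eqref{E:count}, $n\ge c'j$. This contradicts Theorem \ref{T:vertical} for $\ell=\ell_H$.

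The representation therefore factors through the maximal tensor product of $C_r^*(\PSL_2(\R))$ and $C_r^*(H)$. The first of these algebras is nuclear, so the product is $C_r^*(G)$.
\end{proof}

\begin{corollary}\label{C:coamenable}
Let $G$ and $\Gamma$ be as in Theorem \ref{T:main}. If $\Gamma$ is coamenable in $G$, or more generally if some simple factor of $G$ has almost invariant vectors in $L^2(\Gamma\backslash G)$, then $\Gamma$ is a lattice.
\end{corollary}
\begin{proof}
The simple factors are nonamenable, so none of them has almost invariant vectors in a tempered representation.
\end{proof}

\begin{corollary}\label{C:laplace}
Let $G$ and $\Gamma$ be as in Theorem \ref{T:main}, with $H$ connected, and let $X$ be the symmetric space of $G$. If $\Gamma\backslash X$ has infinite volume then $\lambda_0(\Gamma\backslash X)=\lambda_0(X)$. For $X=\HH^2\times\HH^2$ this value is $\frac12$.
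\end{corollary}
\begin{proof}
The inequality $\lambda_0(\Gamma\backslash X)\le\lambda_0(X)$ holds for every discrete group. By Theorem \ref{T:main}, the spectrum of the Laplacian on $\Gamma\backslash X$ is contained in its spectrum on $X$, which gives the reverse inequality.
\end{proof}

\begin{thebibliography}{BFMV}
\small
\bibitem[AMS]{AMS} H. Abels, G. Margulis and G. Soifer, \emph{Semigroups containing proximal linear maps}, Israel J. Math. 91 (1995).
\bibitem[BGL]{BGL} U. Bader, T. Gelander and A. Levit, \emph{Spectral gap for products and a strong normal subgroup theorem}, arXiv:2411.07033.
\bibitem[BS]{BS} U. Bader and Y. Shalom, \emph{Factor and normal subgroup theorems for lattices in products of groups}, Invent. Math. 163 (2006).
\bibitem[BISG]{BISG} R. Boutonnet, A. Ioana and A. Salehi Golsefidy, \emph{Local spectral gap in simple Lie groups and applications}, Invent. Math. 208 (2017).
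\bibitem[BFMV]{BFMV} N. Brody, D. Fisher, M. Mj and W. van Limbeek, \emph{Greenberg--Shalom's commensurator hypothesis and applications}, arXiv:2308.07785.
\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem[Cr]{Cr} D. Creutz, \emph{Stabilizers of actions of lattices in products of groups}, Ergodic Theory Dynam. Systems 37 (2017).
\bibitem[DM]{DM} E. B. Davies and N. Mandouvalos, \emph{Heat kernel bounds on hyperbolic space and Kleinian groups}, Proc. London Math. Soc. 57 (1988).
\bibitem[FMV]{FMV} D. Fisher, M. Mj and W. van Limbeek, \emph{Commensurators of normal subgroups of lattices}, arXiv:2202.04027.
\bibitem[FG]{FG} M. Fr\k{a}czyk and T. Gelander, \emph{Infinite volume and infinite injectivity radius}, Ann. of Math. 197 (2023).
\bibitem[FO]{FO} M. Fr\k{a}czyk and H. Oh, \emph{Zariski dense non-tempered subgroups in higher rank of nearly optimal growth}, preprint.
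\bibitem[Ge]{Ge} T. Gelander, \emph{Things we can learn by considering random locally symmetric manifolds}, arXiv:2407.21208.
\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).
\bibitem[Gr]{Gr} L. Greenberg, \emph{Commensurable groups of Moebius transformations}, in Discontinuous Groups and Riemann Surfaces, Ann. of Math. Studies 79 (1974).
\bibitem[HT]{HT} Y. Hartman and O. Tamuz, \emph{Stabilizer rigidity in irreducible group actions}, Israel J. Math. 216 (2016).
\bibitem[HS]{HS} M. Hochman and B. Solomyak, \emph{On the dimension of Furstenberg measure for $\SL_2(\R)$ random matrix products}, Invent. Math. 210 (2017).
\bibitem[LS]{LS} S. Lalley and T. Sellke, \emph{Hyperbolic branching Brownian motion}, Probab. Theory Related Fields 108 (1997).
\bibitem[Le]{Le} F. Ledrappier, \emph{Harmonic measures and Bowen--Margulis measures}, Israel J. Math. 71 (1990).
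\bibitem[MY]{MY} S. Machado and Y. Yifrach, \emph{Local spectral gap and the Stuck--Zimmer conjecture}, arXiv:2609.39424.
\bibitem[MR]{MR} C. Maclachlan and A. Reid, \emph{The Arithmetic of Hyperbolic 3-Manifolds}, Springer, 2003.
\bibitem[Ma]{Ma} G. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.
\bibitem[Qu]{Qu} J.-F. Quint, \emph{Divergence exponentielle des sous-groupes discrets en rang sup\'erieur}, Comment. Math. Helv. 77 (2002).
\bibitem[SG]{SG} A. Salehi Golsefidy, \emph{Super-approximation, I: $\mathfrak p$-adic semisimple case}, Int. Math. Res. Not. (2017).
\bibitem[SZ]{SZ} G. Stuck and R. Zimmer, \emph{Stabilizers for ergodic actions of higher rank semisimple groups}, Ann. of Math. 139 (1994).
\bibitem[Su]{Su} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979).
\end{thebibliography}

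\end{document}
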